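\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\title{Ricci flat K\"ahler cones, K-stability and the heat kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbf{C}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ddb}{\sqrt{-1}\partial\dbar}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Fut}{\mathrm{Fut}}
\newcommand{\reg}{\mathrm{reg}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\begin{abstract}
We give a new proof of the theorem of Collins-Sz\'ekelyhidi that K-stability characterizes the Fano cone singularities with a Ricci flat K\"ahler cone metric. It uses neither Gromov-Hausdorff limits nor the minimal model program. The main step is a direct construction of peak holomorphic functions from the heat kernel of the link.
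\end{abstract}
\maketitle

\section{Introduction}

A basic question about a Fano manifold is whether it carries a K\"ahler-Einstein metric. By the work of Chen-Donaldson-Sun~\cite{CDS} (see also Tian~\cite{Tian}) the answer is governed by K-stability. Collins-Sz\'ekelyhidi~\cite{CS} extended this to Ricci flat K\"ahler cones, and so to Sasaki-Einstein manifolds. The purpose of this paper is to give a simpler proof of their theorem. The terminology is recalled in Section~\ref{sec:def}.

\begin{thm}\label{thm:main}
Let $(X,\xi)$ be a normalized Fano cone singularity, smooth away from its vertex. Let $G$ be a compact group of automorphisms which commutes with the flow of $\xi$ and contains it. The following are equivalent.
\begin{enumerate}
\item $(X,\xi)$ has a Ricci flat K\"ahler cone metric.
\item $(X,\xi)$ is $G$-equivariantly K-stable.
\item The K-stability condition holds for all $G$-equivariant special degenerations with log terminal central fiber.
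\end{enumerate}
\end{thm}

We know of two earlier approaches to the existence statement. The proof in \cite{CS} follows the continuity method, as in \cite{Sz,DaS}. Its core is a partial $C^0$ estimate, obtained from Cheeger-Colding theory and an analysis of iterated tangent cones in the manner of Donaldson-Sun~\cite{DS1,DS2}. Liu-Sz\'ekelyhidi~\cite{LS} later proved such estimates under a Ricci lower bound alone, again through the structure of limit spaces. The second approach, due to Li~\cite{Li} and Huang~\cite{Hu}, also allows non-isolated singularities. In Li's version the equation is rewritten as a weighted soliton equation \cite{AJL}, and is solved under a uniform stability condition by the variational method \cite{BBJ,HL}. Quantization \cite{Zh} gives a short route to results of this uniform type. The passage from K-stability to uniform stability, however, rests on the finite generation theorems of \cite{LXZ,BLXZ}, and hence on the minimal model program and the boundedness of complements.

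We keep the continuity method, and the outline of \cite{CDS,DaS,CS}: we produce a normal limit, show that its symmetry group is reductive, and apply Luna's slice theorem. Each of these steps is carried out by more elementary means.

In Section~\ref{sec:C0} we prove the partial $C^0$ estimate on a single smooth link, without taking any limit. The peak function is $He^{\sqrt{-1}kv}$, where $H$ is the heat kernel and the phase $v$ solves a linear elliptic equation. An $L^1$ form of Bochner's formula shows that this function is almost holomorphic at a scale where the entropy is almost constant. The passage from an almost holomorphic function to a holomorphic one follows \cite{DS1}. Entropy pinching is a familiar tool under Ricci lower bounds, see Cheeger-Jiang-Naber~\cite{CJN}. A weighted energy of one-forms, improved at almost self-similar scales and then iterated, appears in recent work of Li-Zhang~\cite{LZ} on K\"ahler-Ricci shrinkers, and Jian-Song~\cite{JS} use the Hodge heat flow along the K\"ahler-Ricci flow. Section~\ref{sec:phase} is a static argument of this kind, and we claim no priority for the general scheme.

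In Section~\ref{sec:limit} we define the limit cone as the spectrum of a limit of coordinate rings. In Section~\ref{sec:aut} we prove reductivity by Matsushima's eigenfunction argument, so we need no uniqueness theorem for singular twisted metrics. The existence proof is completed in Section~\ref{sec:proof}. There we record the twisting form by a single linear map, which removes the approximation by hypersurfaces used in \cite{DaS,CS}. Irregular Reeb fields need no separate treatment. Section~\ref{sec:futaki} contains the formulas for the Futaki invariant. In Section~\ref{sec:converse} we prove that existence implies stability. That argument is essentially Berman's~\cite{Bm} (see \cite{CS,LWX} for cones), and we claim no simplification of it. From \cite{CS} we take only the definitions and the choice of continuity path.

\section{Basic definitions}\label{sec:def}

Let $X=\mathrm{Spec}\,R$ be a normal affine variety of dimension $n\geq2$. Let $\xi$ generate a compact torus $\T$ of automorphisms, and write $\xi=\sqrt{-1}(Z-\overline Z)$ with $Z$ holomorphic. We call $\xi$ a \emph{Reeb field} if
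\[ R=\C\oplus\bigoplus_{w>0}R_w,\qquad Zf=wf\ \text{ for }f\in R_w. \]
The weight $w$ determines a character of $\T$, and each $R_w$ is finite dimensional. We denote the vertex by $0$. The pair $(X,\xi)$ is a \emph{normalized Fano cone singularity} if some $mK_X$ has a trivializing section $\Omega$ with $L_Z\Omega=mn\Omega$. We write $dV=|\Omega|^{2/m}$. From now on $X\setminus0$ is smooth and $G$ is as in Theorem~\ref{thm:main}.

Let $X\subset V$ be a $G$-equivariant embedding in a vector space whose coordinates $z_j$ have weights $w_j>0$. Let $b=\mathrm{diag}(b_j)$ be an integer matrix commuting with $G$, which we also view as the vector field $\sum b_jz_j\partial_{z_j}$. For $u\in\C^*$ put $X_u=u^{-b}X$. The ideal of the flat limit $Y=\lim_{u\to0}X_u$ consists of the terms of lowest $b$-weight of the equations of $X$. If $Y$ is normal, this is a $G$-equivariant \emph{special degeneration}. For Reeb fields $\xi'$ on $Y$ near $\xi$, define $a_0,a_1$ by
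\[ \sum_w e^{-sw}\dim\C[Y]_w=\frac{(n-1)!\,a_0(\xi')}{s^n}+\frac{(n-2)!\,a_1(\xi')}{s^{n-1}}+O(s^{2-n}), \]
where the weights are those of $\xi'$. These are smooth functions of $\xi'$, since the multigraded Hilbert series is rational. Let $D_b$ be the derivative at $s=0$ along the Reeb fields with weights $w_j+sb_j$.

\begin{defn}[\cite{CS}]
The Futaki invariant of a special degeneration is
\[ \Fut=\frac{a_0}{n-1}D_b\Big(\frac{a_1}{a_0}\Big)+\frac{a_1D_ba_0}{n(n-1)a_0}. \]
We call $(X,\xi)$ $G$-equivariantly K-stable if $\Fut\geq0$ for each $G$-equivariant special degeneration, with equality only when $(Y,\xi)\cong(X,\xi)$.
\end{defn}

We will see in Section~\ref{sec:futaki} that $mK_Y$ has a trivializing section $\Omega_Y$ of weight $mn$. Define $A(W)$ by $L_W\Omega_Y=mA(W)\Omega_Y$, for holomorphic vector fields $W$ commuting with $\xi$. We will also see there that
\begin{equation}\label{eq:fut}
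\Fut=\frac{a_0}{2}\big(A(b)-n\bar b\big),\qquad\text{where }\ \bar b=-\frac{D_ba_0}{na_0}.
\end{equation}

A \emph{radial function of degree} $t>0$ is a smooth positive $\T$-invariant function $r$ on $X\setminus0$ with $Z(r^2)=tr^2$, such that $\omega=\frac12\ddb r^2$ is positive. Then $\omega$ is the cone metric over the Sasakian manifold $L=\{r=1\}$, whose Reeb field is $\xi/t$. The volume of $L$ is $t^n$ times a constant depending only on $(X,\xi)$. Elements of $R_w$ have degree $q=w/t$ in $r$. The metric sought in Theorem~\ref{thm:main} is a Ricci flat one with $t=1$. On $V$ itself the equation
\[ \sum|z_j|^2\rho_V^{-2w_j}=1 \]
defines a radial function $\rho_V$ of degree one. The form $\ddb\log\rho_V$ is semipositive, with kernel $\C Z$. We refer to \cite{BG,FOW} for these facts.

We identify \emph{basic}, that is Reeb invariant, functions $u$ on $L$ with functions of degree zero on the cone. The function $r^2u$ is harmonic precisely when $\Delta u=-4nu$ on $L$. For real basic $u$, the transverse Bochner formula reads
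\begin{equation}\label{eq:lich}
\int_L(\Delta u)^2-4n|\nabla u|^2=2\int_L|\nabla^-u|^2+\Ric_\omega(\nabla u,\nabla u).
\end{equation}
Here $\nabla^-u$ is the $J$-anti-invariant part of the transverse Hessian. It vanishes precisely when the $(1,0)$-gradient of $r^2u$ is holomorphic. In particular, if $\Ric_\omega\geq0$ then the non-zero basic eigenvalues of $-\Delta$ are at least $4n$.

Fix a $G$-equivariant embedding $\pi:X\to V_0$ in a unitary representation with positive weights, and let $\rho_0=\rho_{V_0}$. We look for $G$-invariant radial functions of degree $t$ with
\begin{equation}\label{eq:cont}
\omega^n=c\,(\rho_0\circ\pi)^{-2n(1-t)}\,dV
\end{equation}
for some constant $c>0$. A solution has $\Ric_\omega=2n(1-t)\pi^*\ddb\log\rho_0\geq0$.

\begin{prop}\label{prop:open}
The set $I$ of $t\in(0,1)$ for which \eqref{eq:cont} has a $G$-invariant solution is non-empty and open.
\end{prop}
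\begin{proof}
Write $r=(e^\phi\rho_0\circ\pi)^t$ and $\alpha=\pi^*\ddb\log\rho_0$. The equation becomes
\[ (\alpha+\ddb\phi)^{n-1}=c'e^{h-2nt\phi}\alpha^{n-1} \]
for a fixed $G$-invariant basic function $h$. At $t=0$ the transverse Calabi-Yau theorem \cite{EK} gives a solution, unique up to constants. The implicit function theorem, with $c'$ as an additional unknown, gives invariant solutions for small $t$. At $t\in I$ the linearization is $\Delta+4n$ on basic functions. It is invertible by \eqref{eq:lich}, since $\Ric_\omega$ is transversally positive.
\end{proof}

\section{The partial $C^0$ estimate}\label{sec:C0}

In this section we fix one radial function, with $\Ric_\omega\geq0$ and $\mathrm{Vol}(L)\geq\kappa$. All constants depend only on $n$ and $\kappa$, and degrees are taken with respect to $r$.

\begin{thm}\label{thm:C0}
There are $c,D>0$ with the following property. If $\{F_\alpha\}$ is an $L^2(L)$-orthonormal basis of the span of the homogeneous holomorphic functions with degrees in $(0,D]$, then $\sum|F_\alpha|^2\geq c$ on $L$.
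\end{thm}

\subsection{The heat kernel}
The link $(L,g)$ has dimension $\nu=2n-1$, and $\Ric_g\geq(\nu-1)g$. Hence its diameter is at most $\pi$, and balls of radius $s\leq1$ have volume comparable to $s^\nu$. In this section $\xi$ denotes the unit Reeb field of $L$, $\eta$ the dual one-form, and $\Phi=\nabla\xi$. We recall that
\[ d\eta=2g(\Phi\,\cdot,\cdot),\qquad|\nabla\Phi|\leq C,\qquad\Box\eta=2(\nu-1)\eta, \]
where $\Box=dd^*+d^*d$. For a function $f$ put $d^cf=g(\Phi\nabla f,\cdot)$. Then $df+\sqrt{-1}d^cf$ is complex linear on $\ker\eta$.

Fix $x\in L$. Let $P_\tau=e^{\tau\Delta}$, let $H=H_\tau=(4\pi\tau)^{-\nu/2}e^{-f}$ be the heat kernel based at $x$, and let $d_x$ be the distance from $x$. We write $\|\cdot\|_p$ for the $L^p$ norm of the Riemannian measure, and $\|\cdot\|_{p,\tau}$ for that of the probability measure $H_\tau\,d\mathrm{vol}$. For $\tau\leq1$ the estimates of Li-Yau~\cite{LY} and Hamilton~\cite{Ham} give
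\begin{gather}
C^{-1}\tau^{-\nu/2}e^{-d_x^2/3\tau}\leq H\leq C\tau^{-\nu/2}e^{-d_x^2/5\tau},\label{eq:gauss}\\
P_{\tau/2}u\leq Ce^{d_x^2/2\tau}P_\tau u(x)\quad\text{for }u\geq0,\label{eq:harnack}\\
\|\nabla f\|_{2,\tau}^2\leq C\tau^{-1},\qquad H|\nabla f|^2\leq C\tau^{-1-\nu/2}.\label{eq:grad}
\end{gather}
Bochner's formula gives $|e^{-\tau\Box}\gamma|\leq P_\tau|\gamma|$ for one-forms $\gamma$.

By \eqref{eq:gauss} and \eqref{eq:grad}, the entropy $\mathcal W=\int(\tau|\nabla f|^2+f-\nu)H$ is bounded. By Ni's formula~\cite{Ni},
\[ \mathcal W'=-2\tau\int\Big(\big|\nabla^2f-\tfrac{g}{2\tau}\big|^2+\Ric_g(\nabla f,\nabla f)\Big)H. \]
Therefore $\epsilon(\tau)=\|2\tau\nabla^2f-g\|_{2,\tau}$ satisfies $\int_0^1\epsilon(\tau)^2\,d\tau/\tau\leq C$. Averaging over $\tau_0\in[1/8,1]$, we can choose $\tau_0$ so that
\begin{equation}\label{eq:sum}
\sum_{j\geq0}\epsilon(\tau_j)^2\leq C,\qquad\tau_j=8^{-j}\tau_0.
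\end{equation}

\subsection{The phase function}\label{sec:phase}
When $\epsilon(\tau)$ is small, the form $\eta-2\tau d^cf$ is almost closed. We need to know that it is almost exact. The following inequality is the key to this.

\begin{lem}\label{lem:L1}
Let $\beta$ be a smooth one-form, and let $\gamma=\beta-dv$ minimize $\|\gamma\|_{2,\tau}$ over all functions $v$. Then
\[ \|\gamma\|_{1,\tau}\leq\epsilon(\tau)\|\gamma\|_{2,\tau}+2\sqrt\tau\,\|d\beta\|_{2,\tau}. \]
\end{lem}
\begin{proof}
The minimizer is smooth, and satisfies $d^*(H\gamma)=0$ and $d\gamma=d\beta$. For a constant $a>0$ let $\varrho=(a^2+|\gamma|^2)^{1/2}$. With adjoints taken for the measure $H\,d\mathrm{vol}$, the Weitzenb\"ock formula on one-forms is
\[ d^*d+dd^*=\nabla^*\nabla+\Ric_g+\nabla^2f. \]
We apply it to $\gamma$ and pair with $\gamma/\varrho$, obtaining
\[ \int\langle d\beta,d(\gamma/\varrho)\rangle H=\int\Big(\langle\nabla\gamma,\nabla(\gamma/\varrho)\rangle+\frac{(\Ric_g+\nabla^2f)(\gamma,\gamma)}{\varrho}\Big)H. \]
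Pointwise we have
\begin{align*}
\langle\nabla\gamma,\nabla(\gamma/\varrho)\rangle&=\frac{|\nabla\gamma|^2-|\nabla\varrho|^2}{\varrho}\geq\varrho\,|\nabla(\gamma/\varrho)|^2,\\
\langle d\beta,d(\gamma/\varrho)\rangle&\leq\varrho\,|\nabla(\gamma/\varrho)|^2+\frac{|d\beta|^2}{2a}.
\end{align*}
Since $\Ric_g\geq0$, it follows that $\int\varrho^{-1}\nabla^2f(\gamma,\gamma)H\leq\|d\beta\|_{2,\tau}^2/2a$. We multiply by $2\tau$ and use $|\gamma|-a\leq|\gamma|^2/\varrho\leq|\gamma|$ to get
\[ \|\gamma\|_{1,\tau}\leq a+\int|2\tau\nabla^2f-g|\,|\gamma|\,H+\frac\tau a\|d\beta\|_{2,\tau}^2. \]
Now apply the Cauchy-Schwarz inequality and optimize in $a$.
\end{proof}

\begin{lem}\label{lem:iterate}
The numbers $e_j=\tau_j^{-1/2}\inf_v\|\eta-dv\|_{2,\tau_j}$ are bounded by a uniform constant.
\end{lem}
\begin{proof}
Let $\tau=\tau_j$ and let $\gamma=\eta-dv$ be the minimizer. By Lemma~\ref{lem:L1},
\[ \|\gamma\|_{1,\tau}\leq\sqrt\tau\,(\epsilon(\tau)e_j+C). \]
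Since $\eta$ is an eigenform of $\Box$, the form $\gamma'=e^{(\nu-1)\tau}e^{-\tau\Box/2}\gamma$ again differs from $\eta$ by an exact form. By \eqref{eq:harnack},
\[ |\gamma'|\leq CP_{\tau/2}|\gamma|\leq Ce^{d_x^2/2\tau}\|\gamma\|_{1,\tau}. \]
By \eqref{eq:gauss} we have $\int e^{d_x^2/\tau}H_{\tau/8}\leq C$, and so
\[ e_{j+1}\leq C_1\big(\epsilon(\tau_j)e_j+1\big). \]
If $C_1\epsilon(\tau_j)\leq1/2$, then $e_{j+1}\leq\max(e_j,2C_1)$. By \eqref{eq:sum} the number of other indices is bounded, and for those $e_{j+1}\leq C(e_j+1)$. Finally $e_0\leq\sqrt8$.
\end{proof}

\begin{prop}\label{prop:phase}
For each $\delta\in(0,1)$ there are a time $\tau\leq\delta^2$, bounded below in terms of $\delta,n,\kappa$, and a real function $v$, such that $\gamma=\eta-2\tau d^cf-dv$ satisfies
\[ \|H\gamma\|_2\leq\delta\,\tau^{1/2-\nu/4}. \]
\end{prop}
\begin{proof}
Let $\delta_1\leq\delta$, to be chosen below. By \eqref{eq:sum} there is a $\tau=\tau_j\leq\delta_1^2$ with $\epsilon(\tau)\leq\delta_1$, where $j$ is bounded in terms of $\delta_1$. Let $\beta=\eta-2\tau d^cf$ and let $\gamma$ be its minimizer. We have
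\[ |d\beta|\leq C|2\tau\nabla^2f-g|+C\tau|\nabla f|, \]
so $\|d\beta\|_{2,\tau}\leq C\delta_1$ by \eqref{eq:grad}. Lemma~\ref{lem:iterate} and \eqref{eq:grad} give $\|\gamma\|_{2,\tau}\leq C\sqrt\tau$. Lemma~\ref{lem:L1} then gives $\|H\gamma\|_1\leq C\delta_1\sqrt\tau$.

The form $H\gamma$ is coclosed, and $d(H\gamma)=H(d\beta-df\wedge\gamma)$. By \eqref{eq:gauss} and \eqref{eq:grad} we get $\|d(H\gamma)\|_2\leq C\tau^{-\nu/4}$. For $s\leq1$ the spectral theorem and \eqref{eq:gauss} now imply
\[ \|H\gamma\|_2\leq\|e^{-s\Box}(H\gamma)\|_2+\sqrt s\,\|d(H\gamma)\|_2\leq Cs^{-\nu/4}\delta_1\sqrt\tau+C\sqrt s\,\tau^{-\nu/4}. \]
With $s=\delta_1^{4/(\nu+2)}\tau$ the right hand side is $C\delta_1^{2/(\nu+2)}\tau^{1/2-\nu/4}$. It remains to take $\delta_1$ small.
\end{proof}

\subsection{Holomorphic functions}
We need two standard estimates, which play the same roles as in \cite{DS1}. Let $\Pi$ be the orthogonal projection of $L^2(L)$ onto the closure of $R|_L$. Let $\dbar_bu$ be the antilinear part of $du|_{\ker\eta}$. Both operators commute with $\T$.

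\begin{lem}\label{lem:hormander}
If $u$ is Lipschitz and $\xi u=\sqrt{-1}qu$ with $q\geq0$, then
\[ \|u-\Pi u\|_2^2\leq\frac{C}{q+1}\|\dbar_bu\|_2^2. \]
\end{lem}
\begin{proof}
The manifold $X\setminus0$ carries a complete K\"ahler metric, and $\Ric_\omega+\ddb r^2\geq2\omega$. By H\"ormander's estimate in the form of \cite[Theorem 4.1]{Dem}, the distance from $r^qu$ to the holomorphic functions in $L^2(e^{-r^2}\omega^n)$ is at most $C\|\dbar(r^qu)\|$. The nearest holomorphic function has the same $\T$-weight, so it is $r^q\Pi u$. Since $|\dbar(r^qu)|=r^{q-1}|\dbar_bu|$, integration in $r$ gives
\[ \Gamma(q+n)\|u-\Pi u\|_2^2\leq C\,\Gamma(q+n-1)\|\dbar_bu\|_2^2.\qedhere \]
\end{proof}

\begin{lem}\label{lem:sup}
Let $k\geq1$ and $D_k=d-\sqrt{-1}k\eta$. If all components of $F\in R$ have degree in $[k-\sqrt k,k+\sqrt k]$, then on $L$
\[ |F|+k^{-1/2}|D_kF|\leq Ck^{\nu/4}\|F\|_2. \]
\end{lem}
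\begin{proof}
A holomorphic function of degree $q$ is harmonic on the cone. It is therefore an eigenfunction of $D_k^*D_k$, with eigenvalue $(q-k)^2+(\nu-1)q\leq Ck$. So $F=U_{1/k}$, where $U_s=e^{-sD_k^*D_k}U_0$ and $\|U_0\|_2\leq C\|F\|_2$. The curvature of $D_k$ and its covariant derivative are bounded by $Ck$, and $\Ric_g\geq0$. Thus
\begin{align*}
(\partial_s-\Delta)|U|^2&=-2|D_kU|^2,\\
(\partial_s-\Delta)|D_kU|^2&\leq Ck\big(|D_kU|^2+|U|^2\big).
\end{align*}
For a large constant $C'$, the function $Q=s|D_kU|^2+C'|U|^2$ satisfies $(\partial_s-\Delta)Q\leq Q$ for $s\leq1/k$. Hence $Q_{1/k}\leq eP_{1/k}Q_0\leq Ck^{\nu/2}\|F\|_2^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C0}]
Take $\tau,v,\gamma$ from Proposition~\ref{prop:phase}, for a small $\delta$ to be fixed at the end. No constant below depends on $\delta$. Let $k=1/2\tau$ and
\[ \sigma=He^{\sqrt{-1}kv}. \]
Then $D_k\sigma=-(df+\sqrt{-1}d^cf+\sqrt{-1}k\gamma)\sigma$, and consequently
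\[ \|\sigma\|_2\leq Ck^{\nu/4},\quad\|(\xi-\sqrt{-1}k)\sigma\|_2\leq Ck^{1/2+\nu/4},\quad\|\dbar_b\sigma\|_2\leq C\delta k^{1/2+\nu/4}. \]
Decompose $\sigma=\sum\sigma_q$, with $\xi\sigma_q=\sqrt{-1}q\sigma_q$, and set $F=\sum_{|q-k|\leq k/2}\Pi\sigma_q$. The omitted $\sigma_q$ have total norm at most $Ck^{-1/2+\nu/4}$, and $k^{-1/2}\leq2\delta$. With Lemma~\ref{lem:hormander} this gives
\begin{equation}\label{eq:close}
\|\sigma-F\|_2\leq C\delta k^{\nu/4}.
\end{equation}

Write $F=\sum_{j\in\mathbf Z}F_j$, where $F_j$ collects the degrees with $j\leq2(q-k)/\sqrt k<j+1$. The first two bounds on $\sigma$ give $\sum(1+j^2)\|F_j\|_2^2\leq Ck^{\nu/2}$, and so $\sum\|F_j\|_2\leq Ck^{\nu/4}$. We apply Lemma~\ref{lem:sup} to each $F_j$, with $k$ replaced by one of its degrees. By Kato's inequality, $\Sigma=\sum|F_j|$ has Lipschitz constant at most $Ck^{(\nu+1)/2}$.

By \eqref{eq:gauss} we have $|\sigma|\geq4c_0k^{\nu/2}$ on $B(x,k^{-1/2})$. Suppose that $\Sigma(x)\leq c_0k^{\nu/2}$. Then $|F|\leq\Sigma\leq2c_0k^{\nu/2}$ on a ball $B(x,c_1k^{-1/2})$, and hence $\|\sigma-F\|_2\geq c_2k^{\nu/4}$. We fix $\delta$ so small that this contradicts \eqref{eq:close}. Now $k$ is bounded, so there is a uniform $D\geq2k$, and
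\[ c_0k^{\nu/2}\leq\Sigma(x)\leq\sum_j\|F_j\|_2\Big(\sum_\alpha|F_\alpha(x)|^2\Big)^{1/2}\leq Ck^{\nu/4}\Big(\sum_\alpha|F_\alpha(x)|^2\Big)^{1/2}. \]
As $x$ was arbitrary, the theorem follows.
\end{proof}

\section{The limit cone}\label{sec:limit}

Let $T=\sup I$, and choose $t_i\in I$ increasing to $T$. Let $r_i$ be the solutions of \eqref{eq:cont}, with metrics $\omega_i$ and links $L_i$. We scale $r_i$ so that $\max_{L_i}\rho_0\circ\pi=1$. Absorbing the constant into a multiple $\Omega_i$ of $\Omega$, we have
\begin{equation}\label{eq:i}
\omega_i^n=(\rho_0\circ\pi)^{-2n(1-t_i)}|\Omega_i|^{2/m}.
\end{equation}
The results of Section~\ref{sec:C0} hold uniformly in $i$. From now on constants may depend on the weights involved, but not on $i$. We pass to subsequences freely.

\subsection{The limit ring}
For each $w$, fix a unitary $G$-module $R'_w$ isomorphic to $R_w$. Choose $G$-equivariant isometries $f\mapsto f_i$ from $R'_w$ to $R_w$, where $R_w$ has the $L^2$ norm of the normalized measure on $L_i$. By Lemma~\ref{lem:sup}, the $L^2$ and $L^\infty$ norms on $R_w$ are uniformly equivalent. The multiplication maps are thus bounded, and we can assume that they all converge. This makes $R'=\bigoplus R'_w$ a graded algebra with an action of $G$, in which
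\[ \sup_{L_i}|(fh)_i-f_ih_i|\to0. \]

\begin{lem}\label{lem:cutoff}
Let $0\neq h\in R'_w$, scaled so that $|h_i|\leq1$ on $L_i$ for all $i$. Then $\int_{L_i}\log|h_i|\geq-C$. For $\ell\geq1$ the basic functions
\[ \chi_\ell=\min\Big(1,\max\Big(0,\,2-\ell^{-1}\log(1-\log|h_i|)\Big)\Big) \]
are supported in $\{|h_i|\geq\exp(1-e^{2\ell})\}$, and $\|\nabla\chi_\ell\|_2+\|1-\chi_\ell\|_2\leq C/\ell$.
\end{lem}
\begin{proof}
Since $u=\log|h_i|$ is plurisubharmonic on the cone, we have $\Delta u\geq-C$ on $L_i$. So $u\leq P_1u+C\leq c\int u+C$, by \eqref{eq:gauss} and $u\leq0$. As $\sup u\geq-C$, the first claim follows. Testing $\Delta u\geq-C$ against $(1-u)^{-1}$ gives $\int|\nabla\log(1-u)|^2\leq C$. To justify this, replace $|h_i|^2$ by $(|h_i|^2+\epsilon)/(1+\epsilon)$ and let $\epsilon\to0$. The bounds on $\chi_\ell$ follow from these two estimates.
\end{proof}

\begin{prop}\label{prop:ring}
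The algebra $R'$ is a finitely generated normal domain.
\end{prop}
\begin{proof}
If $f,h$ are homogeneous and non-zero, then $\int\log|f_ih_i|\geq-C$ by Lemma~\ref{lem:cutoff}, and so $fh\neq0$. Thus $R'$ is a domain.

For normality it suffices to consider a quotient $f/h$ of non-zero homogeneous elements which is integral over $R'$. It has some weight $w\geq0$, and its integral equation gives $|f_i|\leq C|h_i|+o(1)$ on $L_i$. Hence, for fixed $\ell$ and large $i$, we have $|f_i/h_i|\leq C+1$ on the support of $\chi_\ell$. We apply Lemma~\ref{lem:hormander} to $\chi_\ell f_i/h_i$, following the idea in \cite{DS1}. This gives $F\in R_w$ with $\|\chi_\ell f_i/h_i-F\|_2\leq C/\ell$, so that $\|f_i-Fh_i\|_2\leq C/\ell$. Letting $i\to\infty$ and then $\ell\to\infty$, we see that $f$ lies in the finite dimensional space $hR'_w$.

For finite generation, let $B\subset R'$ be generated by a basis $z_j$ of $\bigoplus_{0<w\leq D}R'_w$, with $D$ from Theorem~\ref{thm:C0}. Since $R'$ has the same Hilbert function as $R$, we have $\dim B\leq n$. Fix a Reeb field $\xi'\in\mathrm{Lie}\,\T$ with integer weights. Choose polynomials $p_1,\ldots,p_n$ in the $z_j$, homogeneous of the same $\xi'$-degree, whose only common zero on $\mathrm{Spec}\,B$ is the vertex. Substituting $(z_j)_i$ for $z_j$ gives maps $p^{(i)}:X\to\C^n$.

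Under the functions $(z_j)_i$, a sequence of points $x_i\in L_i$ subconverges to a point of $\mathrm{Spec}\,B$. By Theorem~\ref{thm:C0} this point is not the vertex. So $|p^{(i)}|\geq c$ on $L_i$ for large $i$. By homogeneity $p^{(i)}$ is finite, and $\{|p^{(i)}|<c\}\subset\{r_i<1\}$. Its degree $e$ is determined by the Hilbert series of $R$, so is independent of $i$.

Given any $f\in R'$, consider the characteristic polynomial of $f_i$ for the map $p^{(i)}$. Its coefficients are polynomials on $\C^n$ of bounded degree, uniformly bounded on the ball of radius $c$. In the limit, $f$ satisfies a monic equation of degree $e$ over $\C[p_1,\ldots,p_n]$. By the primitive element theorem, the fraction field of $R'$ is finite over that of $\C[p_1,\ldots,p_n]$. The finiteness of integral closure now shows that $R'$ is a finite module over this ring.
\end{proof}

\subsection{The limit metric}
Enlarge $D$ so that $R'$ and $R$ are generated in weights at most $D$, and so that the components of $\pi$ have weight at most $D$. Let $V$ be the dual of $\bigoplus_{0<w\leq D}R'_w$. Then $Y=\mathrm{Spec}\,R'$ is a normal $n$-dimensional subvariety which spans $V$. The functions $(z_j)_i$ embed $X$ in $V$, with image $X_i$. We regard $r_i$ and $\Omega_i$ as living on $X_i$, where $\pi$ becomes the restriction of a linear $G$-map $\pi_i:V\to V_0$. The pairs $(X_i,\pi_i)$ lie in one orbit of the reductive group $\Gamma=GL(V)^G$.

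By construction, the ideals of $X_i$ converge to that of $Y$ in each weight. So $X_i\to Y$ in the multigraded Hilbert scheme, which is projective and embeds equivariantly in a product of Grassmannians \cite{HS}. By flatness, the convergence is smooth and of multiplicity one along $Y_\reg$. Our scaling of $r_i$ means that $\max_{L_i}|\pi|=1$, and so we can assume $\pi_i\to\pi_\infty\neq0$. We put
\[ Y^\circ=Y_\reg\setminus\pi_\infty^{-1}(0). \]

\begin{prop}\label{prop:limit}
The variety $Y$ is log terminal, and $mK_Y$ has a trivializing section $\Omega_Y$ of weight $mn$. Along $Y^\circ$, the $r_i$ converge smoothly to a $G$-invariant radial function $r$ of degree $T$, with $C^{-1}\rho_V^T\leq r\leq C\rho_V^T$ and
\begin{equation}\label{eq:limit}
\omega^n=(\rho_0\circ\pi_\infty)^{-2n(1-T)}|\Omega_Y|^{2/m}.
\end{equation}
On each compact subset of $V\setminus0$ we have $\omega\geq c\,\omega_{Euc}$. If $T=1$, then $r$ extends to a smooth radial function on $Y_\reg$.
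\end{prop}
\begin{proof}
Theorem~\ref{thm:C0} and Lemma~\ref{lem:sup} give $c\leq|z|\leq C$ and $|\nabla z_j|\leq C$ on $L_i$. By homogeneity $r_i$ is comparable to $\rho_V^{t_i}$, and $\omega_i\geq c\,\omega_{Euc}$ on compact subsets of $V\setminus0$.

By \eqref{eq:i}, the measures $|\Omega_i|^{2/m}$ have bounded mass on bounded subsets of $V$. So the $\Omega_i$ converge along $Y_\reg$ to a holomorphic section $\Omega_Y$. On compact subsets of $Y^\circ$ we have $|\Omega_i|^{2/m}\geq c\,\omega_{Euc}^n$, so $\Omega_Y\not\equiv0$. By Hurwitz's theorem $\Omega_Y$ has no zeros on $Y_\reg$. Being homogeneous it is algebraic, and so it trivializes $mK_Y$. By Fatou's lemma $|\Omega_Y|^{2/m}$ has locally finite mass on $Y$, which means that $Y$ is log terminal.

On compact subsets of $Y^\circ$ the right hand side of \eqref{eq:i} converges smoothly. Together with $\omega_i\geq c\,\omega_{Euc}$ this gives $\omega_i\leq C\omega_{Euc}$. We now use the Evans-Krylov theorem in the form of Wang~\cite{Wa}: a continuous plurisubharmonic solution of a Monge-Amp\`ere equation, with bounded Laplacian and positive H\"older right hand side, satisfies interior $C^{2,\alpha}$ estimates. Schauder estimates then give smooth convergence.

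If $T=1$, the same reasoning shows that $\omega\leq C\omega_{Euc}$ on $Y^\circ$ near any point of $Y_\reg$. The locally bounded function $r^2$ extends plurisubharmonically to $Y_\reg$, and neither $\omega$ nor $\omega^n$ charges the analytic set $Y_\reg\setminus Y^\circ$. So $r^2$ has locally bounded Laplacian and solves \eqref{eq:limit} on $Y_\reg$. It is smooth by \cite{Wa} again.
\end{proof}

Let $L^\circ=\{r=1\}\cap Y^\circ$, which has finite volume. The uniform Sobolev inequality on $L_i$, a consequence of \eqref{eq:gauss}, passes to compactly supported functions on $L^\circ$. Apply Lemma~\ref{lem:cutoff} to a homogeneous $h\neq0$ vanishing on $Y\setminus Y^\circ$. In the limit we obtain compactly supported basic Lipschitz functions on $L^\circ$ with
\begin{equation}\label{eq:cut}
0\leq\chi_\ell\leq1,\qquad\|\nabla\chi_\ell\|_2+\|1-\chi_\ell\|_2\to0.
\end{equation}
With these cutoffs Moser iteration applies to bounded functions on $L^\circ$, and gives
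\begin{equation}\label{eq:moser}
\sup u\leq C\|u\|_2\qquad\text{if $u$ is bounded and }\Delta u\geq-4nu.
\end{equation}

\section{Automorphisms of the limit}\label{sec:aut}

If $T<1$, let $S\subset\Gamma$ be the stabilizer of the pair $(Y,\pi_\infty)$, and let $Y^*=Y^\circ$. If $T=1$, let $S$ be the stabilizer of $Y$, and let $Y^*=Y_\reg$. In both cases $S$ preserves $Y^*$, and $r$ is smooth there. We view the Lie algebra $\mathfrak s$ of $S$ as a space of linear holomorphic vector fields. By \eqref{eq:limit}, each $W\in\mathfrak s$ satisfies $L_W\omega^n=A(W)\omega^n$. Our goal in this section is the following.

\begin{prop}\label{prop:reductive}
The group $S$ is reductive, and $r$ is invariant under a maximal compact subgroup of its identity component. For $W\in\mathfrak s$, the mean of $W\log r^2$ over $L^\circ$ is $A(W)/n$.
\end{prop}

As in Matsushima's theorem, we identify vector fields with eigenfunctions. The point is to show that these eigenfunctions are bounded.

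\begin{lem}\label{lem:bounded}
For $W\in\mathfrak s$, the basic function $\theta_W=W\log r^2-A(W)/n$ is bounded on $L^\circ$, and $\Delta\theta_W=-4n\theta_W$.
\end{lem}
\begin{proof}
For real $s$, define the bounded basic function $u_s$ on $Y^*$ by
\[ (1+u_s)r^2=e^{-2s\,\mathrm{Re}\,A(W)/n}\,(e^{sW})^*r^2. \]
The K\"ahler metrics with potentials $(1+u_s)r^2$ and $r^2$ have the same volume form. By the arithmetic-geometric mean inequality $r^2u_s$ is subharmonic, that is $\Delta u_s\geq-4nu_s$. Since $u_0=0$ and $s$ can have either sign, the derivative $\dot u_0=2\,\mathrm{Re}\,\theta_W$ satisfies $\Delta\dot u_0=-4n\dot u_0$.

Let $M_s=\max(0,\sup u_s,\sup u_{-s})$. The identity $(1+u_s)\,(e^{sW})^*(1+u_{-s})=1$ implies that $|u_{\pm s}|\leq M_s$. For a compact set $K\subset L^\circ$ and small $s$, the inequality \eqref{eq:moser} gives
\[ M_s\leq C\max_\pm\|u_{\pm s}\|_2\leq C_K|s|+C\,\mathrm{Vol}(L^\circ\setminus K)^{1/2}M_s. \]
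Choosing $K$ large we get $M_s\leq C|s|$, so $\mathrm{Re}\,\theta_W$ is bounded. The same argument applies to $\sqrt{-1}W$.
\end{proof}

\begin{lem}\label{lem:field}
Let $\theta$ be a real, bounded, $G$-invariant function on $L^\circ$ with $\Delta\theta=-4n\theta$. Then $\int\theta=0$, and $\theta=W\log r^2$ for some $W\in\mathfrak s+\C Z$.
\end{lem}
\begin{proof}
Integration by parts gives
\[ \int|\nabla(\chi_\ell\theta)|^2=4n\int\chi_\ell^2\theta^2+\int|\nabla\chi_\ell|^2\theta^2. \]
By \eqref{eq:cut} we have $\nabla\theta\in L^2$, and then $4n\int\theta=\lim\int\langle\nabla\chi_\ell,\nabla\theta\rangle=0$.

Extend $\chi_\ell\theta$ to a $\T$-invariant function of degree zero on $V\setminus0$, supported away from $Y\setminus Y^\circ$, and restrict it to $L_i$. Letting $\ell\to\infty$ slowly, we obtain uniformly bounded basic functions $u_i$ on $L_i$. They converge to $\theta$ in $L^2_{loc}$ along $L^\circ$, and
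\[ \int u_i\to0,\qquad\int|\nabla u_i|^2-4nu_i^2\to0. \]
Let $u_i'$ be the part of $u_i$ with eigenvalues in $[4n,4n+1]$. There are no basic eigenvalues in $(0,4n)$. Hence $\|u_i-u_i'\|_2\to0$, and the left hand side of \eqref{eq:lich} for $u_i'$ tends to zero. It follows that $\|\nabla^-u_i'\|_2\to0$, and so $\nabla^-\theta=0$.

Thus the $(1,0)$-field $W$ defined by $\iota_W\partial\dbar r^2=\dbar(r^2\theta)$ is holomorphic and $G$-invariant on $Y^\circ$. Contracting with $\overline Z$ shows that $W\log r^2=\theta$. Since $\nabla\theta\in L^2$ and $\omega\geq c\,\omega_{Euc}$, the functions $W(z_j)$ are locally square integrable on $Y_\reg$. They therefore extend holomorphically to $Y_\reg$, and to $Y$ by normality. They lie in $R'_{w_j}$, so they are linear. Hence $W\in\mathrm{Lie}\,\Gamma$, and $W$ is tangent to $Y$. This finishes the proof if $T=1$.

Suppose that $T<1$. As $r^2\theta$ is harmonic, we have $L_W\omega^n=0$. By \eqref{eq:limit}, $W\log(\rho_0^2\circ\pi_\infty)$ is then a constant $h$. Applying $\dbar$, we see that $\pi_\infty Wz$ lies in the kernel of $\ddb\log\rho_0$ at $\pi_\infty z$, for each $z\in Y^\circ$. This kernel is spanned by $Z$, and $Z\log\rho_0^2=1$. So $\pi_\infty(W-hZ)=0$, which says that $W-hZ\in\mathfrak s$.
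\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reductive}]
The formula for the mean follows from the two lemmas, applied to the real and imaginary parts of $\theta_W$.

Let $\mathfrak p$ be the real space of those $W\in\mathfrak s+\C Z$ for which $W\log r^2$ is real. It contains $Z$. A field $W\in\mathfrak s+\C Z$ is determined by $W(r^2)$, since $\iota_W\partial\dbar r^2=\dbar\,W(r^2)$. So the lemmas show that
\[ \mathfrak s+\C Z=\mathfrak p\oplus\sqrt{-1}\mathfrak p. \]
For $W\in\mathfrak p$ the flow $e^{\sqrt{-1}sW}$ preserves $r$. It is therefore bounded in $GL(V)$, because $r$ is comparable to $\rho_V^T$ and $Y$ spans $V$.

If $T=1$ then $Z\in\mathfrak s$. If $T<1$, then $\mathfrak s$ is the kernel of the linear form $h$ on $\mathfrak s+\C Z$ defined by $\pi_\infty W=h(W)Z\pi_\infty$. This form is real on $\mathfrak p$, since the flows above are bounded. In both cases $\mathfrak s$ is the complexification of $\sqrt{-1}(\mathfrak p\cap\mathfrak s)$. The latter is the Lie algebra of the compact group $\{g\in S:g^*r=r\}$, and the proposition follows.
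\end{proof}

\section{Proof of the main result}\label{sec:proof}

In this section we show that (3) implies (1) in Theorem~\ref{thm:main}. It is clear that (2) implies (3), and the remaining implication is proved in Section~\ref{sec:converse}. We use the following consequence of Luna's slice theorem and the Hilbert-Mumford criterion.

\begin{lem}[{\cite[Proposition 1]{Don}}]\label{lem:luna}
Let a reductive group $\Gamma$ act linearly on a projective space. Suppose that $y$ lies in the closure of the orbit of $x$, and that its stabilizer $S$ is reductive. Then there are $g\in\Gamma$ and a one-parameter subgroup $\lambda$ of $S$ with $\lim_{u\to0}\lambda(u)gx=y$.
\end{lem}

If $T=1$ we apply this to $x=X_1$ and $y=Y$ in the Hilbert scheme. If $T<1$ we apply it to $x=(X_1,\pi_1)$ and $y=(Y,\pi_\infty)$, in the product of the Hilbert scheme with $\mathbf P(\mathrm{Hom}(V,V_0)\oplus\C)$. By Proposition~\ref{prop:reductive} the lemma applies, and after conjugating in $S$ we can assume that $\lambda(S^1)$ preserves $r$.

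Choose coordinates in which $Z$ is diagonal and $\lambda(u)=u^{-b}$. We have obtained a $G$-equivariant special degeneration of $gX_1\cong X$ to the log terminal variety $Y$. The mean of $b(\log r^2)$ over $L^\circ$ is $A(b)/n$ by Proposition~\ref{prop:reductive}, and it is $T\bar b$ by Proposition~\ref{prop:mean} below. So \eqref{eq:fut} becomes
\begin{equation}\label{eq:final}
\Fut=-\frac{na_0}{2}(1-T)\,\bar b.
\end{equation}

Suppose that $T<1$. The maps $\pi_1g^{-1}u^b$ converge as $u\to0$, so $\pi_1g^{-1}$ involves only coordinates with $b_j\geq0$. Its components generate the coordinate ring of $gX_1$. Thus on $gX_1$ every $z_l$ equals a polynomial in these coordinates. If $b_l$ were negative, $z_l$ would be the term of lowest weight in this relation, and would vanish on $Y$. Since $Y$ spans $V$, we conclude that $b_l\geq0$ for all $l$.

Now apply Proposition~\ref{prop:mean} to $\rho_V$, formed with the present coordinates. It shows that $\bar b$ is the mean of
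\[ \frac{\sum b_j|z_j|^2}{\sum w_j|z_j|^2} \]
over the link of $Y$ in the unit sphere. If $b\neq0$ then $\bar b>0$, and \eqref{eq:final} contradicts (3). So $b=0$, and $(Y,\pi_\infty)=g\cdot(X_1,\pi_1)$. Then $Y^\circ=Y\setminus0$, and \eqref{eq:limit} gives a smooth $G$-invariant solution of \eqref{eq:cont} at $t=T$. This is impossible, since $I$ is open and $T=\sup I$.

Therefore $T=1$, and $\Fut=0$ by \eqref{eq:final}. Condition (3) gives $(Y,\xi)\cong(X,\xi)$. By Proposition~\ref{prop:limit}, $r$ is a smooth radial function of degree one on $Y_\reg\cong X\setminus0$, with $\omega^n=|\Omega_Y|^{2/m}$. This is the required Ricci flat K\"ahler cone metric. \qed

\section{The algebraic Futaki invariant}\label{sec:futaki}

Here we prove \eqref{eq:fut}, and the formula for $\bar b$ used above. The arguments do not depend on the preceding four sections. Let $Y$ be the central fiber of any special degeneration, and let $\T'$ be the torus of automorphisms of $Y$ generated by $\xi$ and $b$.

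The total space $\mathcal X\subset V\times\C$ of the family $X_u$ is smooth over $\C$ along $Y_\reg$. The forms $(u^b)^*\Omega$ on $X_u$ define a rational relative $m$-canonical form, with no zeros or poles for $u\neq0$. Since $Y$ is reduced and irreducible, we can write it as $u^p\Omega_u$, where $\Omega_u$ converges along $Y_\reg$ to a nowhere vanishing section $\Omega_Y$. By equivariance, $\Omega_Y$ has weight $mn$ under $Z$ and weight $p$ under $b$. In other words
\begin{equation}\label{eq:omega}
(u^b)^*\Omega=u^{mA(b)}\Omega_u,\qquad\Omega_u\to\Omega_Y.
\end{equation}

Since $A$ is linear and $A(\xi)=n$, the next result implies \eqref{eq:fut}. It is proved differently in \cite{CS}. Our argument is the ramification formula of Benson and Crawley-Boevey~\cite{BCB}.

\begin{prop}
For each Reeb field $\xi'\in\mathrm{Lie}\,\T'$ we have
\[ \frac{a_1(\xi')}{a_0(\xi')}=\frac{n-1}{2}A(\xi'). \]
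\end{prop}
\begin{proof}
By continuity and scaling we can assume that $\xi'$ has integer weights. Choose a Noether normalization $B=\C[p_1,\ldots,p_n]\subset\C[Y]$, with all $p_j$ of degree $d$. Let $e$ be the rank of $\C[Y]$ over $B$, and let $\delta$ be the degree of a generator of its determinant. A graded free resolution over $B$ shows that the Hilbert series is
\[ \frac{e-\delta s+O(s^2)}{(1-e^{-ds})^n}=\frac{e}{(ds)^n}\Big(1+\Big(\frac{nd}{2}-\frac\delta e\Big)s+O(s^2)\Big). \]
The discriminant of the trace form has degree $2\delta$. As $Y$ is normal, its divisor is the pushforward of the ramification divisor. Now $m$ times the ramification divisor is cut out by the function $(dp_1\wedge\cdots\wedge dp_n)^m/\Omega_Y$, of degree $m(nd-A(\xi'))$. Taking its norm we get $2\delta=e(nd-A(\xi'))$. The coefficient of $s$ in the bracket is therefore $A(\xi')/2$.
\end{proof}

For smooth links, the next formula is the variation of the volume computed by Martelli-Sparks-Yau~\cite{MSY}.

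\begin{prop}\label{prop:mean}
Let $Y^*\subset Y_\reg$ be a dense Zariski open set, invariant under $\T'$. Let $r$ be a $\T'$-invariant radial function of degree $T$ on $Y^*$, comparable to $\rho_V^T$. Then the mean of $b(\log r^2)$ over $L^*=\{r=1\}$ is $T\bar b$.
\end{prop}
\begin{proof}
Replacing $r$ by $r^{1/T}$ changes neither $L^*$ nor its normalized measure, so we can assume that $T=1$. Let $\xi'\in\mathrm{Lie}\,\T'$ be a Reeb field near $\xi$, with holomorphic field $Z'$ and weights $w_j'$. The function $s\mapsto\log r(e^{sZ'}y)$ is convex, and is within a bounded distance of $\log\rho_V(e^{sZ'}y)$. So $\mu=Z'\log r^2$ lies between the least and the greatest of the numbers $w_j'/w_j$.

The hypersurface $L^*$ is thus also the link of a radial function $r'$ of degree one for $\xi'$, with contact form $\eta/\mu$. We claim that
\begin{equation}\label{eq:vol}
\int_{L^*}\mu^{-n}\,\eta\wedge(d\eta)^{n-1}=c_n\,a_0(\xi').
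\end{equation}
Both sides are continuous in $\xi'$ and homogeneous of degree $-n$. We can therefore assume that $\xi'$ generates an effective circle action.

The function $\log r'$ is plurisubharmonic on $Y^*$ and locally bounded on $Y\setminus0$. It defines a bounded metric of positive curvature on the ample $\mathbf Q$-line bundle $\mathcal O(1)$ over the normal projective variety $(Y\setminus0)/\C^*$. By Bedford-Taylor theory, its Monge-Amp\`ere measure does not charge proper subvarieties, and has total mass equal to the degree $(n-1)!\,a_0(\xi')$. Up to a dimensional factor, the left hand side of \eqref{eq:vol} is the mass of $Y^*/\C^*$. This proves the claim. Differentiating \eqref{eq:vol} at $\xi$ in the direction $b$ gives the result.
\end{proof}

\section{K-stability of Ricci flat cones}\label{sec:converse}

It remains to prove that (1) implies (2). Let $r$ be a Ricci flat radial function of degree one, with link $L$. Then $\omega^n$ is a constant multiple of $dV$, since the logarithm of the ratio is basic and pluriharmonic.

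For a basic function $\phi$ such that $re^\phi$ is a radial function, let $d\mu_\phi$ be the normalized volume form of its link. The energy $E$ is defined by $E(0)=0$ and $\delta E=\int\delta\phi\,d\mu_\phi$. For any bounded basic $\phi$ we put
\[ \mathcal L(\phi)=-\frac1{2n}\log\int_Le^{-2n\phi}\,d\mu_0=-\frac1{2n}\log\int_{\{re^\phi<1\}}dV+\text{const}. \]
A path $\phi_s$ of bounded basic functions is a \emph{subgeodesic} if $\log r(x)+\phi_{\mathrm{Re}\,\zeta}(x)$ is plurisubharmonic in $(x,\zeta)$. We use two known results.

\begin{enumerate}
\item[(a)] (Guan-Zhang~\cite{GZ}.) Two smooth potentials $\phi_0,\phi_S$ are joined by a $C^1$ weak geodesic $\phi_s$, $0\leq s\leq S$. It is the largest subgeodesic with these boundary values, and $E(\phi_S)-E(\phi_0)=S\int\dot\phi_0\,d\mu_{\phi_0}$.
\item[(b)] (Berndtsson~\cite{Bn}.) Along a subgeodesic which is Lipschitz in $s$, the function $\mathcal L(\phi_s)$ is convex. If it is affine, then any two of the functions $re^{\phi_s}$ differ by an automorphism of $X$ commuting with $\T$.
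\end{enumerate}

Statement (b) is usually given for a log Fano pair $(M,\Delta)$, see \cite[Appendix C]{BBEGZ}. There it concerns $-\log\int_Me^{-\varphi_s}$ for bounded metrics $\varphi_s$ on $-(K_M+\Delta)$, and in the affine case their curvatures are related by a holomorphic flow preserving $\Delta$. To pass to cones (compare \cite[Appendix]{DS2}), let $(M,\Delta)$ be the quotient of $X\setminus0$ by a rational Reeb field $\xi'\in\mathrm{Lie}\,\T$. The pseudoconvex domains $\{re^{\phi_s}<1\}$ are the unit disc bundles of such a path of metrics, and their volumes are proportional to $\int_Me^{-\varphi_s}$. The flow lifts to $X$, and after dilations it maps these domains to one another. It commutes with $\xi'$. It then commutes with $\T$, provided that $\xi'$ separates the characters of a set of generators of $R$ from all other characters in $R$. This holds for a generic rational $\xi'$ near $\xi$.

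Consider a special degeneration, and define the smooth subgeodesic
\[ \psi_s(x)=\log\rho_V(e^{sb}x)-\log r(x)-C_0, \]
with $C_0$ chosen so that $\psi_0\leq0$. The derivative of $E(\psi_s)$ is the mean of $b(\log\rho_V^2)$ over the link of $e^{sb}X$. These varieties converge to $Y$ as currents, so by Proposition~\ref{prop:mean}
\[ \lim_{s\to\infty}E(\psi_s)/s=\bar b. \]
Next, we bound the volume of $\{re^{\psi_s}<1\}$ from below by integrating \eqref{eq:omega} near one smooth point of $Y$. This gives
\[ \mathcal L(\psi_s)\leq sA(b)/n+C. \]
Let $\phi^S_s$ be the geodesic from $0$ to $\psi_S$. The derivative of $\mathcal L(\phi_s^S)$ at $s=0$ is $\int\dot\phi^S_0\,d\mu_0$, so by (a) and (b)
\begin{equation}\label{eq:sandwich}
\frac sS\,E(\psi_S)\leq\mathcal L(\phi^S_s)\leq\frac sS\,\mathcal L(\psi_S).
\end{equation}
Letting $S\to\infty$ we obtain $n\bar b\leq A(b)$, that is $\Fut\geq0$.

Suppose now that $\Fut=0$. By maximality we have $\phi^S_s\geq\max(\psi_s,-Cs)$ for $S\geq1$. Since $|\dot\psi_s|\leq C$, convexity in $s$ then gives $|\dot\phi^S_s|\leq C$. Extended by $\psi_s$ for $s\geq S$, the path $\phi^S$ is still a subgeodesic, and hence it increases with $S$. We claim that
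\begin{equation}\label{eq:upper}
\psi_s\leq\phi^S_s\leq\psi_s+C,
\end{equation}
as in Phong-Sturm~\cite{PS}. To see this, define a function on $\mathcal X\cap\{|u|<1\}$ by
\[ \Psi(u^{-b}x,u)=r(x)\exp\phi^S_{-\log|u|}(x). \]
Near $u=0$ it equals $e^{-C_0}\rho_V$, so it is continuous and plurisubharmonic. A homogeneous Noether normalization of $Y$ extends to a finite map from $\mathcal X\cap\{|u|\leq u_0\}$ to $\C^n\times\{|u|\leq u_0\}$, for a small $u_0>0$. The maximum of $\Psi$ over the fibers of this map is plurisubharmonic. For $|u|\geq u_0$, the function $\Psi$ is bounded on bounded sets independently of $S$. By the maximum principle in $u$, the same is true for $|u|\leq u_0$. By homogeneity this proves \eqref{eq:upper}.

The upper semicontinuous regularization of $\lim_S\phi^S$ is thus a subgeodesic $\phi_s$, Lipschitz in $s$, with $|\phi_s-\psi_s|\leq C$. By \eqref{eq:sandwich} we have $\mathcal L(\phi_s)=s\bar b$. So (b) provides automorphisms $g_s$, commuting with $\T$, such that $g_s^*(re^{\phi_s})=re^{\phi_1}$. The maps $h_s=e^{sb}g_s:X\to V$ are $\T$-equivariant, and
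\[ C^{-1}r\leq\rho_V\circ h_s\leq Cr. \]
Their components are bounded in the spaces $R_{w_j}$. Along a sequence $s\to\infty$ they therefore converge to an equivariant morphism $h:X\to Y$, with $h^{-1}(0)=\{0\}$. It follows that $h$ is finite, and it is surjective since $Y$ is irreducible of dimension $n$. So $h^*:\C[Y]\to R$ is injective. The two rings have the same Hilbert function, and hence $h$ is an isomorphism $(X,\xi)\cong(Y,\xi)$. This completes the proof of Theorem~\ref{thm:main}. \qed

\section{Further discussion}

Theorem~\ref{thm:C0} makes no use of an equation for the metric. If $M$ is a Fano manifold and $\omega\in2\pi c_1(M)$ satisfies $\Ric(\omega)\geq\epsilon\omega$, then a suitable power of the induced norm on $K_M$ is a radial function with non-negative Ricci curvature. The volume of its link is bounded below in terms of $\epsilon$ and $\dim M$. So Section~\ref{sec:C0} also gives a proof of the partial $C^0$ estimate in this setting, a result known from \cite{LS}. Since the argument involves no compactness, its constants are computable in principle.

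The smoothness of $X\setminus0$ is used for the continuity method, and for the heat kernel estimates and integrations by parts on the link. Our proof therefore does not cover the non-isolated singularities treated in \cite{Li,Hu}. It would be interesting to extend it to that case.

\end{document}
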